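\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{corollarylet}[theoremlet]{Corollary}
\newtheorem{limitlemma}[theoremlet]{Limit Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RP}{\mathbb RP}
\newcommand{\K}{\mathsf K}

\begin{document}
\title{Finiteness in Dimension Four Without a Volume Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lower bound on sectional curvature and an upper bound on diameter allow only finitely many diffeomorphism types of closed simply connected $4$--manifolds. No bound on volume is assumed. In particular, only finitely many closed orientable smooth $4$--manifolds admit positive sectional curvature.
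\end{abstract}
\maketitle

Write $\mathcal M_{k,v}^{D}(n)$ for the class of closed Riemannian $n$--manifolds $M$ with
\[
\sec M\ge k,\qquad \operatorname{vol}M\ge v,\qquad \operatorname{diam}M\le D .
\]
Suppose first that $v>0$. Cheeger \cite{Ch} proved that the members of this class which also satisfy an upper curvature bound fall into finitely many diffeomorphism types. The upper bound was removed by Grove, Petersen and Wu \cite{GPW} and Perelman \cite{Per1} for $n\ne4$, and by Pro and Wilhelm \cite{PW} for $n=4$. In each of these theorems the role of $v$ is to prevent collapse. We show that simply connected $4$--manifolds may be allowed to collapse.

\begin{theoremlet}\label{main}
For any $k\in\R$ and $D>0$, the simply connected members of $\mathcal M_{k,0}^{D}(4)$ fall into finitely many diffeomorphism types.
\end{theoremlet}

For homeomorphism types this follows from the theorems of Gromov \cite{Gro} and Freedman \cite{Fr}. So Theorem \ref{main} is a statement about smooth structures, of which a simply connected $4$--manifold can have infinitely many \cite{FM}. Along any such infinite family, and for any choice of metrics, $(\min\sec)\cdot\operatorname{diam}^2$ must tend to $-\infty$. Rescaling and Synge's theorem give

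\begin{corollarylet}\label{pos}
Up to diffeomorphism, only finitely many closed orientable $4$--manifolds admit positive sectional curvature. Only finitely many closed simply connected $4$--manifolds admit nonnegative, or almost nonnegative, sectional curvature.
\end{corollarylet}

To our knowledge, conclusions of this kind were previously available only under an additional hypothesis, such as an upper curvature bound \cite{Ch,Tus}, a lower volume bound \cite{PW}, or a continuous symmetry \cite{HK,GW}.

The manifolds $L(p,1)\times S^1$ show that Theorem \ref{main} needs a hypothesis on $\pi_1$. The theorem fails in dimension $6$ \cite{Tot}, and it fails for Ricci curvature \cite{ShaY}. It also fails if the diameter bound is replaced by an upper volume bound, because elliptic surfaces can be collapsed with curvature bounded below \cite{PP}.

The closest earlier work on the collapsed case is due to Yamaguchi \cite{Y1}. He described collapsed $4$--manifolds up to homeomorphism as singular fiber spaces. For a $3$--dimensional limit he constructed a locally smooth local circle action, and observed that this determines the diffeomorphism type in the simply connected case. We follow his strategy of rescaling and reverse induction on the dimension of the limit, which goes back to \cite{SY}, and we quote his rescaling and soul theorems.

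For limits of dimension $1$ and $2$, two further problems must be solved. The pieces have to be controlled smoothly, and so do the maps that glue them. The second problem is essential, since regluing two copies of $T^2\times D^2$ in a fixed manifold already produces the infinite family of \cite{FM}.

\section*{Outline of the Proof}

In Section \ref{why} we reduce Theorem \ref{main} to

\begin{limitlemma}\label{limit}
Let $M_\alpha$ be closed simply connected $4$--manifolds with $\sec\ge-1$ that converge to a compact space $X$ of dimension $1$, $2$ or $3$. Then infinitely many of the $M_\alpha$ are diffeomorphic to each other.
\end{limitlemma}

A small ball about $p\in X$ lifts to a smooth domain $W(p)\subset M_\alpha$, which we call a \emph{conical ball}. After rescaling, $W(p)$ becomes a large ball in a sequence whose limit has nonnegative curvature and dimension greater than $\dim X$. Section \ref{balls} develops the tools for this induction. The four parts that follow are numbered by $4-\dim X$.

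Part 0 proves a finiteness theorem for noncollapsed domains with boundary. Part 1 constructs smooth local circle actions over $3$--dimensional limits and bounds their invariants. Part 2 identifies the conical balls over surfaces and shows that $M_\alpha$ can be cut into pieces from a finite list along $3$--manifolds with finite mapping class group.

In Part 3, $X$ is an interval and $M_\alpha$ is a union of two conical balls. Each of them can run through infinitely many diffeomorphism types, but only by twisting along a disk. We show that the two twists can be absorbed, unless $M_\alpha$ has a circle action. The appendix constructs the fibrations over the top strata.

\section{Why Theorem \ref{main} Follows From Limit Lemma \ref{limit}}\label{why}

Suppose that $\mathcal M^D_{k,0}(4)$ contains pairwise nondiffeomorphic simply connected manifolds $M_\alpha$. Rescale so that $\sec\ge-1$, and then enlarge the metrics until all diameters equal the same constant. A subsequence converges to an Alexandrov space $X$ of positive dimension. If $\dim X=4$, the volumes are bounded below, contrary to \cite[Theorem A]{PW}. Otherwise we contradict Limit Lemma \ref{limit}. \qed

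\section{Notations and Conventions}\label{notation}

From now on, $M_\alpha$ are complete oriented $4$--manifolds with $\sec\ge-1$ that converge in the pointed sense to an Alexandrov space $X$ of dimension $\ell\ge1$. We assume familiarity with \cite{BGP}.

\begin{enumerate}
\item We pass to subsequences without comment, make all assertions for large $\alpha$, and usually omit the index $\alpha$. A sequence of compact manifolds, or of tuples of them, is \textbf{stable} if it contains only finitely many diffeomorphism types. \emph{Bounded} and \emph{fixed} mean independent of $\alpha$. Corners are rounded when necessary.

\item Points of $X$ and their lifts to $M_\alpha$ have the same names. We write $d_p$ both for the distance from $p$ and for a very fine smoothing of its lift. Sets such as $\{d_p\le r\}$ are taken in $M_\alpha$ unless we say otherwise. If $\uparrow_x^z$ is the direction of a segment from $x$ to $z$, and $\varphi''\le\lambda$ along geodesics, then
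\begin{equation}\label{slope}
d\varphi(\uparrow_x^z)\ \ge\ \frac{\varphi(z)-\varphi(x)}{|xz|}-\frac\lambda2|xz| .
\end{equation}
Smoothing affects this by $o(1)$. The conditions that we impose on vector fields are convex, so it is enough to satisfy them near each point.

\item We fix absolute constants $0<\delta\ll\varepsilon\ll1$, and $\tau$ denotes a quantity that tends to $0$ with $\varepsilon$. We call $d_a$ a \textbf{strainer function} at $x$ if $a$ belongs to a $(1,\delta)$--strainer at $x$. Angles with a straining direction almost equal comparison angles, in $X$ and in $M_\alpha$ \cite[Lemma 5.6]{BGP}. Near a point that is not $(2,\varepsilon)$--strained, the gradients of two strainer functions agree up to sign, with an error much smaller than $\varepsilon$. This is the Line Up Proposition of \cite{PW}.

\item $K^2$ is the Klein bottle and $\K$ is the orientable $I$--bundle over it. The \textbf{axes} of $\K$ are two slopes $u,u^*$ that form a basis of $H_1(\partial\K)$. The first generates the center of $\pi_1(\K)$ and is the orbit of a circle action with quotient $D^2(2,2)$. The second is the fiber of $\K$ over the M\"obius band. The axis of a solid torus is its meridian. Intersection numbers of slopes are written $\Delta(\cdot,\cdot)$.

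\item A \textbf{local circle action} is a collection of smooth effective circle actions on invariant open sets that agree up to inversion. On a simply connected manifold it is a circle action.
\end{enumerate}

We use the following facts from topology. Several of them rely on geometrization.

\begin{itemize}
\item[(T1)] Diffeomorphisms of $S^3$ and $S^1\times S^2$ extend over $D^4$ and $S^1\times D^3$ \cite{Cerf,LP}. Hence so do local circle actions: by \cite{OR1} each is conjugate to a linear action or, on $S^1\times S^2$, to the mapping torus of a rotation action. Local circle actions on $S^2$ and $T^2$ are linear, and so extend over $D^3$ and $S^1\times D^2$.

\item[(T2)] On a closed orientable $3$--manifold, only finitely many isotopy classes of diffeomorphisms act trivially in $\operatorname{Out}(\pi_1)$ \cite[Section 2]{HW}. Thus the mapping class group is finite for $S^1\times S^2$, for connected sums of at most two spherical space forms, and for flat and Nil manifolds that are not Seifert fibered over $T^2$ or $S^2(2,2,2,2)$ (cf.\ \cite[Chapter 8]{Hil}). It is also finite for $\K$.

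\item[(T3)] Let $N$ be a compact orientable $3$--manifold with virtually nilpotent $\pi_1$. If $N$ is closed, it is spherical, $S^1\times S^2$, $\RP^3\#\RP^3$, flat or Nil. If $\partial N$ is a nonempty union of tori, then $N$ is a solid torus, $T^2\times I$ or $\K$. If $N$ is homotopy equivalent to a point or a circle, it is a ball or a solid torus.

\item[(T4)] The following are unique up to isotopy \cite{Bon,HKMR,Wald}: the Heegaard torus of a lens space or of $S^1\times S^2$; the Seifert fibration of a prism manifold over $S^2(2,2,a)$, $a\ge2$; the Seifert fibration of a Haken Nil manifold; and a Seifert fibration over $S^2(2,2,2,2)$.

\item[(T5)] A closed simply connected $4$--manifold with a smooth circle action is diffeomorphic to a connected sum of copies of $S^4$, $\pm\mathbb CP^2$ and $S^2\times S^2$ (\cite{Fin}; see also \cite{GW}). By \cite{Gro}, a sequence of such manifolds with $\sec\ge-1$ and bounded diameter is stable.
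\end{itemize}

\section{Conical Balls and Their Rescaled Limits}\label{balls}

We begin with a smooth form of the Fibration--Capping Theorem of \cite{Y1}. It is proved in the appendix.

\begin{lemma}[Fibration Lemma]\label{fib}\mbox{}
\begin{enumerate}
\item Let $S$ be the set of $(\ell,\varepsilon)$--strained points of $X$, or the set of $(2,\varepsilon)$--strained points of a convex surface $C\subset X$. Any compact $Q\subset S$ has a smoothable neighborhood $Z\subset S$, and there is a submersion $\Pi$ from a neighborhood of $Q$ in $M_\alpha$ to $Z$ that is $C^1$--close to the strainer charts of $S$. In the first case $\Pi$ is a bundle. Its closed connected fiber $F$ is called the \textbf{regular fiber}.

\item Let $\ell\in\{2,3\}$, and let $Q$ be a compact set of $(\ell-1,\varepsilon)$--strained points. A neighborhood of $Q$ in $M_\alpha$ is the union of an $F$--bundle over the complement of a thin collar of $\partial X$ and a bundle over a piece of $\partial X$. Each fiber $N$ of the second bundle is bounded by a fiber of the first, and $N\times D^{\ell-1}$ is diffeomorphic to the conical ball, defined below, at a point of $\partial X$.

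\item In either setting, finitely many strainer functions can be $C^1$--approximated within $\tau$ by pullbacks of fixed smooth functions on the bases. In the case of $C$, we require their centers to lie in $C$. The approximation is local and preserves affine relations.
\end{enumerate}
\end{lemma}

\subsection*{Conical balls and walls}
For $p\in X$ and small $r$, $d_p$ is a strainer function on $\bar B(p,r)\setminus\{p\}$. The \textbf{conical ball} is
\[
W(p)=\{d_p\le r\}\subset M_\alpha .
\]
Up to isotopy it depends neither on $r$ nor on the lift of $p$. If $r\to0$ slowly, then $\frac1rM_\alpha\to T_pX$. So in studying $W(p)$ we may assume that $X$ is a cone with vertex $p$.

\begin{lemma}[Star Lemma]\label{star}
Let $P\subset M_\alpha$ be a compact domain that contains a small conical ball about $p$ in its interior. Suppose that at each point of $P$ outside this ball some vector increases $d_p$ and, at boundary points, points out of $P$. Then $P\cong W(p)$.
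\end{lemma}

\begin{proof}
Patch the vectors together. Each flow line runs from the boundary of the small ball to $\partial P$ and meets both transversally.
\end{proof}

Let $t$ be a strainer function at $z$, and let $\sigma$ be small. The \textbf{wall} at $z$ is the $3$--manifold
\[
N=\{t=t(z),\ d_z\le\sigma\}.
\]
Near $z$, the number $dt(\nabla d_z)$ is close to $(t-t(z))/d_z$. So $t$ is a submersion on the box $\{|t-t(z)|\le\sigma/2,\ d_z\le\sigma\}$ and on its side, and $\nabla d_z$ points out of the box. Hence
\begin{equation}\label{wall}
N\times I\cong W(z).
\end{equation}

\begin{lemma}\label{pi1}
The group $\pi_1(W(p))$ is virtually nilpotent, and the image of $\pi_1(F)$ has bounded index in it.
\end{lemma}

\begin{proof}
Inclusions of concentric conical balls are homotopy equivalences. So the first claim follows from the Margulis Lemma of \cite{FY}, and $\pi_1(W(p))$ is generated by loops of length $o(1)$ at $p$.

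Choose a regular point $q$ with $|pq|\ll r$, and a fixed ball $B(q,\rho)$ inside a trivialized neighborhood $F\times D^\ell$. If the index is at least $m$, then words of length at most $m$ in the short generators represent $m$ distinct cosets. They move a lift of $q$ to the centers of $m$ disjoint $\rho$--balls in the universal cover, all within $3|pq|$ of each other. Volume comparison bounds $m$.
\end{proof}

At a regular point $W(q)\cong F\times D^\ell$, so $\pi_1(F)$ is virtually nilpotent as well.

\subsection*{Rescaling}
The next result is \cite[Theorem 3.2]{Y2}. The hypothesis made there, that the ball is not a disk, is used only to produce a critical point.

\begin{theorem}[Yamaguchi]\label{rescale}
Let $\ell\le3$. For a suitable lift of $p$, either the distance from it has no critical points in the punctured ball, so that $W(p)\cong D^4$, or there are $s_\alpha\to0$ such that all these critical points lie within $s_\alpha$ of $p$ and
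\[
(s_\alpha^{-1}M_\alpha,p)\longrightarrow (Y,y),\qquad \dim Y>\ell .
\]
The space $Y$ is noncompact and nonnegatively curved.
\end{theorem}

Whenever we mention $Y$, we are in the second case, we use the rescaled metrics, and we write $W=W(p)$. Thus $W\cong\{d_y\le R\}$ for large $R$, and $d_y$ is a strainer function near the level $R$.

The space $Y$ deformation retracts to a soul, which is a compact convex subset without boundary \cite{Per1}. If $\dim Y=4$, then $Y$ is homeomorphic to the interior of $W$ by Perelman's Stability Theorem, and its spaces of directions are spheres \cite{Kap1}. So the following applies (\cite{Y1}; see also \cite{Ge}).

\begin{theorem}[Yamaguchi]\label{soul}
A complete noncompact nonnegatively curved Alexandrov $4$--space whose spaces of directions are spheres is homeomorphic to an open disk bundle over its soul.
\end{theorem}

For smooth information we use a convex set that may be larger than the soul.

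\begin{lemma}[Core Lemma]\label{core}
There is a proper convex function $\beta\colon Y\to[0,\infty)$, with smooth lifts to $M_\alpha$, whose zero set $C\subset Y$ is homotopy equivalent to $Y$ and has the following properties.
\begin{enumerate}
\item At points of $M_\alpha$ away from $C$, every direction toward a point of $C$ decreases $\beta$. Moreover, $W\cong\{\beta\le\eta\}$ for each $\eta>0$.
\item Every ray from a point of $C$ makes an angle $\ge\frac\pi2$ with every direction tangent to $C$.
\item $\dim C\le\dim Y-\ell$. If $\ell\ge2$, infinitely many rays issue from each point of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_1,b_2,\dots$ be dense among the Busemann functions of $Y$, taken convex and normalized to vanish at $y$. Put $\beta=\sum2^{-n}e^{b_n}$, and subtract the minimum. A noncompact sublevel set would contain a ray. Some $b_n$ increases somewhere along that ray, and hence is unbounded on it. So $\beta$ is proper, and its gradient flow gives $C\simeq Y$. Approximating the $b_n$ by distances from far points gives lifts with $\operatorname{Hess}\beta\ge-o(1)$ on bounded sets.

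The first claim of (1) is \eqref{slope} for $-\beta$. For $z\in C$ it gives $\langle\nabla\beta,\nabla d_z\rangle>0$ away from $C$. So $\{\beta\le\eta\}$ is isotopic to a large ball about $z$, and hence to one about $y$.

Along a segment in $C$ each $e^{b_n}$ is affine. Since $b_n$ is convex, it is constant there. Thus all Busemann functions are constant on $C$, which gives (2).

Take points of $X$ near $p$ whose comparison angles at $p$ pairwise exceed $\theta$. Segments from $z\in C$ to their lifts converge to rays whose angles are at least $\theta$. So the ray directions at $z$ have packing dimension at least $\ell-1$. At a regular point of $C$ we have $T_zY=\R^{\dim C}\times T'$, and by (2) the rays lie in $T'$. This proves (3).
\end{proof}

\begin{lemma}\label{segment}
If $C$ is a point $z$, then $W\cong W(z)$. If $C$ is a circle, then $W$ is a bundle over $S^1$ whose fiber is a wall. If $C$ is a segment $bb'$, then
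\[
W\cong W(b)\cup_NW(b').
\]
Here $N\subset\partial W(b)$ is the wall at the unit vector $v\in T_bY$ tangent to $C$, taken for the distance from the vertex, and likewise at $b'$. If some direction at $b$ makes an angle $>\frac\pi2$ with $v$, then $W\cong W(b')$.
\end{lemma}

\begin{proof}
The first and last claims follow by applying the Star Lemma to $\{\beta\le\eta\}$ with $\eta$ small. In the last case we use that $d_{b'}$ is regular along $C\setminus\{b'\}$.

For a segment choose $\sigma$, then $r$, then $\eta$ small. The parts of $\{\beta\le\eta\}$ where $d_b\le r$ and where $d_{b'}\le r$ are $W(b)$ and $W(b')$ by the Star Lemma. On the remaining part, a positive combination of $\uparrow^{b'}$ and $-\uparrow^{b}$ is tangent to the levels of $\beta$, increases $d_b$ and decreases $d_{b'}$. So this part is a product with cross section $N_0=\{d_b=r,\ \beta\le\eta\}$.

Let $z,z_\pm\in C$ have distances $r$ and $r\pm\sigma r$ from $b$. On $N=\{d_b=r,\ d_z\le\sigma r\}$, a convex combination of $\uparrow^{z_+}$ and $\uparrow^{z_-}$ is tangent to $N$. It points inward along $\partial N$ and decreases $\beta$ outside $N_0$. So $N$ is isotopic to $N_0$. The same vector fields, defined locally along $C$, handle the circle.
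\end{proof}

\begin{lemma}\label{surface}
Suppose that $C$ is a closed surface and $W(z)\cong D^4$ for $z\in C$. Then $W$ is obtained from a $D^2$--bundle over the complement of finitely many disks in $C$ by attaching a $4$--ball along the solid torus over each boundary circle. If these solid tori are unknotted in the boundaries of the balls, then $W$ is a disk bundle over $C$.
\end{lemma}

\begin{proof}
Remove small disks about the finitely many points $q$ that are not $(2,\varepsilon)$--strained in $C$. Take $\Pi$ from the Fibration Lemma, with each $d_q$ replaced by a pullback. The directions toward the points of a strainer in $C$ decrease $\beta$, and their images under $d\Pi$ surround $0$. So $(\Pi,\beta)$ is a submersion along $\{\beta=\eta\}$, and $\Pi$ is a bundle on $\{\beta\le\eta\}$. By the Star Lemma, the parts of $\{\beta\le\eta\}$ near each $q$ and over small disks are $4$--balls. In particular the fiber is a disk. The structure group reduces to $O(2)$ by \cite{Sm}.
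\end{proof}

\begin{lemma}\label{flat}
If the soul of $Y$ is $S^1$, $T^2$ or $K^2$, then $W$ is a smooth bundle over $S^1$ with connected fiber.
\end{lemma}

\begin{proof}
The universal cover of $Y$ splits off the Euclidean space that covers the soul. A suitable linear function on this factor descends to a map $Y\to S^1$ that is onto on $\pi_1$. Locally this map is approximated by strainer functions. Patching their lifts gives a submersion $W\to S^1$ whose gradient is close to the direction of the corresponding lines. Along each of these lines $d_y$ varies by a bounded amount, and it is almost concave near the level $R$. So the lines are almost tangent to $\partial W$, and the map is a submersion on $\partial W$ too.
\end{proof}

We note that an orientable bundle over $S^1$ with fiber a ball or a solid torus is a disk bundle over $S^1$, $T^2$ or $K^2$.

\setcounter{part}{-1}
\part{Limits of Dimension Four}

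The theorem of \cite{PW} is stated for closed manifolds, and we need a version with boundary. As in \cite{PW}, the final extension uses Cerf's theorem. To reach it we use a Morse function in the spirit of \cite{GR} in place of a framed cover.

\section{Noncollapsed Domains}

We use Perelman's concave functions \cite{Per2}, in the form given in \cite[Lemmas 4.2 and 5.2]{Kap1}. Each point $z$ of a $4$--dimensional limit is the strict maximum of a locally defined $1$--Lipschitz function $h$ with $h''\le-20$, and $h$ has smooth lifts with the same bounds. A superlevel set of such a lift is a smooth ball, so the Star Lemma gives

\begin{proposition}\label{four}
If $\ell=4$, then $W(z)\cong D^4$ for all $z\in X$.
\end{proposition}

\begin{theorem}\label{noncollapsed}
If $\dim Y=4$, then $W$ is stable.
\end{theorem}

\begin{proof}
\textbf{Step 1: A function with finitely many critical points.}
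Choose $h_1,\dots,h_m$ as above, and add constants so that $h_j<1$, each set $\{h_j\ge0\}$ lies well inside the domain of $h_j$, and the sets $\{h_j>0\}$ cover $\bar B(y,R)$. Let $h_0=d_y-R$. It satisfies $h_0''\le2$ where $d_y\ge R-1$. Put
\[
f=\max_{0\le j\le m}h_j>0 ,
\]
and smooth its lift. Then $W\cong\{f\le2\}$. Let $J(x)=\{j: h_j(x)=f(x)\}$.

Call $x\in Y$ \emph{$J$--regular} if there are points $z,z'$ and numbers $a\ge0$, $c_0>0$ such that
\[
dh_j(\uparrow^z+a\uparrow^{z'})>c_0\qquad\text{for all }j\in J
\]
at all points of $M_\alpha$ near $x$. Call $x$ \emph{critical} if it is not $J(x)$--regular. Away from the critical points, the lift of $f$ increases at a definite rate along a bounded vector field.

If $h_0(x)>0$, there is a point $z'$ with $dh_0(\uparrow^{z'})>\frac12$, so $x$ is $\{0\}$--regular. Now let $J\ne\{0\}$, and suppose that
\begin{equation}\label{compare}
x'\neq x\quad\text{and}\quad h_j(x')\ge h_j(x)>0\ \text{ for all }j\in J .
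\end{equation}
By \eqref{slope}, we have $dh_j(\uparrow^{x'})\ge10|xx'|$ for $j\in J\setminus\{0\}$, and $dh_0(\uparrow^{x'})\ge-|xx'|$ if $0\in J$. So $x$ is $J$--regular, with the vector $\uparrow^{x'}$ if $0\notin J$ and the vector $\uparrow^{x'}+4|xx'|\uparrow^{z'}$ if $0\in J$. Hence two critical points cannot have the same set $J(x)$, and there are only finitely many of them.

\textbf{Step 2: Regular levels.}
Let $c$ be a regular value, and put $L_\alpha(c)=\{f=c\}$. We claim that there are diffeomorphisms $\psi_{\alpha'\alpha}\colon L_\alpha(c)\to L_{\alpha'}(c)$, compatible under composition, whose displacement is as small as we wish.

Let $g$ be the distance from $\{f\le c\}$, in $Y$ and in $M_\alpha$. Near a point of the level, put $\varphi=d_z+ad_{z'}$, with $z,z',a$ as in Step 1. In $M_\alpha$, shortest segments leave $\{f\le c\}$ in the direction $\nabla f$. By semiconcavity, $\varphi$ decreases at a definite rate along them while they are short. The same holds in $Y$, since any shortest segment becomes a limit of such segments once it is slightly shortened. Thus, at $x\in Y$ with $g(x)>0$ small, every direction $\xi$ toward $\{f\le c\}$ satisfies
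\[
-\langle\xi,\uparrow^z\rangle-a\langle\xi,\uparrow^{z'}\rangle\ge c_0/4 .
\]
The function $-\langle\xi,\cdot\rangle$ is concave on $T_xY$, so $g$ increases along a midpoint of $\uparrow^z$ and $a\uparrow^{z'}$. That is, $g$ is regular at $x$.

Perelman's stability homeomorphisms can be chosen to preserve a regular distance function on compact sets (\cite{Per1}, \cite[Section 7]{Kap2}). So, for small $\theta$, the sets $\{g=\theta\}\subset M_\alpha$ are homeomorphic with displacement $o(1)$. The fields $-\nabla\varphi$ increase both $f$ and $g$, and their patched flow moves $L_\alpha(c)$ to $\{g=\theta\}$ with displacement $O(\theta)$. Homeomorphisms of $3$--manifolds can be approximated by diffeomorphisms, so the claim follows.

The same flow shows that the $L_\alpha(c)$ are uniformly locally contractible. Hence all maps $L_\alpha(c)\to L_{\alpha'}(c)$ of small displacement are homotopic.

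\textbf{Step 3: Critical cells.}
Let $q$ be critical, let $c=f(q)$, and let $x\ne q$ be close to $q$. Then $J=J(x)\subset J(q)$.

If $f(x)\le c$, apply \eqref{compare} with $x'=q$. This gives a vector that increases $f$ and decreases $d_q$. The same vector works if $J=\{0\}$.

If $f(x)\ge c$, then \eqref{compare} shows that $q$ is $J$--regular. So on a fixed neighborhood of $q$ there are vectors $w$, with $|w|\le\frac12$, that increase the $h_j$, $j\in J$, at a definite rate. Choose $x'$ so that $x$ is almost the midpoint of $q$ and $x'$. Since $d_qh_j$ is homogeneous, $h_j(x')-h_j(x)\ge-o(|qx|)$. By \eqref{slope}, $\uparrow^{x'}+w$ increases both $f$ and $d_q$.

Choose $r$ small and then $\eta\ll r$. By the last two paragraphs, $(f,d_q)$ is a submersion on
\[
U'=\{|f-c|\le2\eta,\ r/2\le d_q\le2r\},
\]
and the Star Lemma applies to the cell $H=\{|f-c|\le\eta,\ d_q\le r\}$. Thus $H\cong D^4$.

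To simplify notation, assume that $q$ is the only critical point on its level. The surface $S^\pm=L(c\pm\eta)\cap\{d_q=r\}$ divides $L(c\pm\eta)$ into an outer part $\Lambda^\pm$ and an inner part $A^\pm$. The complement of $H$ in $\{|f-c|\le\eta\}$ is a product, which identifies $(\Lambda^-,S^-)$ with $(\Lambda^+,S^+)$. Write $(\Lambda,S)$ for either. The pair $(U,U')$, where $U=\{|f-c|\le2\eta,\ d_q\ge r/2\}$, deformation retracts to $(\Lambda,S)$.

\textbf{Step 4: Induction on the level.}
Call a regular value $c$ \emph{good} if the sets $\{f\le c\}\subset M_\alpha$ are diffeomorphic by maps whose boundary values are homotopic to $\psi$. By (T2) and the pigeonhole principle, along a subsequence we can then make the boundary values isotopic to $\psi$. Values below $\min f$ are good. We must show that $2$ is good.

Let $\Phi$ denote the stability homeomorphisms between the $M_\alpha$. If $c$ is good and $[c,c']$ has no critical values, extend the diffeomorphisms along flow lines. The new boundary map is homotopic to $\Phi$ inside a product neighborhood of $\{c\le f\le c'\}$. So $c'$ is good.

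Now let $c$ be critical and $c-\eta$ good, and let $\psi^\pm$ be the maps of Step 2 at the levels $c\pm\eta$. The surface $\psi^\pm(S_\alpha^\pm)$ lies in a collar $S^\pm_{\alpha'}\times I$ and separates its ends. It is $\pi_1$--injective there, because $(\psi^\pm)^{-1}$ maps this collar into a larger collar of $S^\pm_\alpha$. So it is isotopic in the collar to $S^\pm_{\alpha'}$ \cite{Wald}, and we may assume that $\psi^\pm$ preserves $\Lambda^\pm$ and $A^\pm$.

As maps $(\Lambda_\alpha,S_\alpha)\to(U_{\alpha'},U'_{\alpha'})$, both $\psi^-$ and $\psi^+$ are homotopic to $\Phi$. So they are homotopic as maps into $(\Lambda_{\alpha'},S_{\alpha'})$. A homotopy between diffeomorphisms of closed orientable surfaces can be deformed to an isotopy. After an isotopy of $\psi^+$, the two maps therefore agree on $S$ and are homotopic on $\Lambda$ relative to $S$.

Arrange that the diffeomorphism of $\{f\le c-\eta\}$ equals $\psi^-$ on the boundary. Extend it as a product over $\Lambda\times I$, by $\psi^+$ over $A^+$, and by Cerf's theorem over $H$. The new boundary map is homotopic to $\psi^+$, so $c+\eta$ is good.
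\end{proof}

\part{Limits of Dimension Three}

We construct a smooth version of Yamaguchi's local circle action. The construction will also let us bound the invariants of the action when the limit is noncompact.

\section{The Local Circle Action}

\begin{proposition}\label{three}
If $\ell=3$, then $W(p)$ is $D^4$ or $S^1\times D^3$, and every wall is a ball or a solid torus.
\end{proposition}

\begin{proof}
If $W(p)\not\cong D^4$, then $\dim Y=4$ and $\dim C\le1$. By Proposition \ref{four}, \eqref{wall} and (T3), the conical balls and walls of $Y$ are balls. Now apply Lemma \ref{segment}. The claim about walls of $X$ follows from \eqref{wall}.
\end{proof}

\begin{theorem}\label{action}
Let $\ell=3$. Let $\Omega$ be either $X$, assumed compact, or a ball $\bar B(y,R)$ near whose boundary $d_y$ is a strainer function. Then the lift of $\Omega$ to $M_\alpha$ carries a local circle action.
\end{theorem}

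\begin{proof}
Let $\Gamma\subset\Omega$ be the compact set of points that are not $(2,\varepsilon)$--strained. A level set of a strainer function $t$ meets $\Gamma$ discretely. Indeed, if $z_n\to z$ in the intersection, then $t$ and $d_z$ strain $z_n$ in almost perpendicular directions. The same holds for functions whose gradient is close enough to that of a strainer function.

\textbf{Step 1: A coordinate along $\Gamma$.}
Cover $\Gamma$ by open sets $B_0,\dots,B_m\subset X$. Here $B_0$ is a thin collar of the sphere $\{d_y=R\}$, if there is one, and the others are balls $B(x_j,r_j)$ of conical radius whose closures miss that sphere. Put $x_0=y$, and let $t=d_{x_j}$ on $B_j\setminus\bigcup_{i<j}\bar B_i$. Let $\mathcal V$ consist of $x_1,\dots,x_m$ and the points of $\Gamma\cap\partial B_j$. This set is finite, and $t$ is a strainer function near $\Gamma\setminus\mathcal V$.

Take small disjoint conical balls $B(q,4\rho)$ for $q\in\mathcal V$. Near each point of $\Gamma$ in the annulus $\rho/2\le d_q\le4\rho$, the Line Up Proposition shows that $t=d_{x_j}$ is $C^1$--close, on the scale $\rho$, to $d_{x_j}(q)\pm d_q$. Interpolating with a cutoff function of $d_q$, we arrange that
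\[
t=\text{const}\pm d_q\qquad\text{near }\Gamma\cap\partial B(q,\rho).
\]
The gradient of $t$ changes very little, so we continue to treat $t$ as a strainer function.

\textbf{Step 2: Cells.}
Let $\Gamma'=\Gamma\setminus\bigcup B(q,\rho)$. For each $c$, surround the finitely many points $z\in\Gamma'\cap\{t=c\}$ by disjoint boxes $\{|t-c|\le\eta,\ d_z\le\sigma\}$. If $\eta\ll\sigma$, their sides miss $\Gamma$, and they contain all points of $\Gamma'$ with $|t-c|\le\eta$.

Partition an interval containing $t(\Gamma')$ in its interior so finely that each subinterval lies in one of the intervals $[c-\eta,c+\eta]$. Include among the division points the values of $t$ where $\Gamma$ meets the spheres $\partial B(q,\rho)$ and $\{d_y=R\}$. Over each subinterval take the corresponding parts of the boxes, discarding those inside a ball $B(q,\rho)$ or outside $\Omega$.

These parts, together with the balls $\bar B(q,\rho)$, are our \emph{cells}. They cover $\Gamma$ and have disjoint interiors. Their boundaries meet $\Gamma$ in finitely many points. Near each such point the boundaries form a level set of $t$, with a cell on each side that lies in $\Omega$. Place a small wall at each of these points.

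\textbf{Step 3: The action.}
Remove from $\Omega$ the interiors of the cells and of the concentric walls of half size. What remains is a compact set that misses $\Gamma$. Apply the Fibration Lemma to it and to the functions that define the cells and walls. The regular fiber is a circle. The fiber over $\partial X$ is an orientable surface with one boundary circle, so it is a disk by Proposition \ref{three}. By \cite{Sm} we obtain a local circle action that rotates the circles and disks and preserves the defining functions.

By Proposition \ref{three} and (T1), the action extends over each wall. It extends to a neighborhood of the wall along a flow that is transverse to the levels of $t$ and is equivariant where the action is already defined. By \eqref{wall} and the Star Lemma, each lifted cell is $D^4$ or $S^1\times D^3$. The action is now defined near its boundary, and (T1) extends it over the interior.
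\end{proof}

Together with (T5), this proves Limit Lemma \ref{limit} when $\dim X=3$.

We record some features of the construction. If a wall is a solid torus, then by Lemma \ref{pi1} the regular fiber is a nonzero and bounded multiple of its core. So the wall has no fixed points and at most one exceptional orbit, whose order is bounded. A cell with no fixed points on its boundary contains at most one fixed point, and its quotient is a $3$--ball. The fixed surfaces follow $\partial X$, and they meet each wall and cell in a connected set.

\begin{lemma}\label{link}
Let $\ell=3$, and apply Theorem \ref{action} to the unit ball of $T_pX$.
\begin{enumerate}
\item If $p\in\partial X$, then $W(p)\cong D^4$ and the action on $\partial W(p)$ rotates a single plane.
\item If $p\notin\partial X$ and there is an exceptional orbit of order $m$ over $e\in\Sigma_p$, then the total angle of $\Sigma_p$ at $e$ is at most $2\pi/m$.
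\item If $p\notin\partial X$ and $\operatorname{diam}\Sigma_p>\frac\pi2$, then $W(p)\cong S^1\times D^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The action on $\partial W(p)$ has a fixed circle and its quotient is a disk. So $b_1(\partial W(p))=0$.

(2) Let $\theta$ be the total angle. Blowing up at $e$, we may assume that the limit is the product of $\R$ with a cone of angle $\theta$. The conical ball has fundamental group $\Z$, and the regular fiber is $m$ times a generator. The $m$--fold covers therefore converge to a nonnegatively curved $3$--dimensional space that is an $m$--sheeted local isometry over the complement of the axis. Since the deck group is generated by short loops, there is one point over the base point. Volume comparison at this point gives $m\theta\le2\pi$.

(3) Let $|\zeta\zeta'|>\frac\pi2$. The Busemann function $b=\langle\zeta,\cdot\rangle$ on $T_pX$ decreases at a definite rate toward far points on the ray $\zeta'$. By \eqref{slope}, its lifts have gradients bounded away from $0$. Suppose that a regular fiber in $\{b>1\}$ is null homotopic in a conical ball. The gradient flow pushes the null homotopy into $\{b\ge1\}$. The radial flow then moves it into the part of $\partial W(p)$ over $B(\zeta,\frac\pi2)$. This part lies in a Seifert manifold with nonempty boundary, whose fibers are essential. So $W(p)$ is not simply connected.
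\end{proof}

\begin{proposition}\label{Ythree}
Suppose that $\dim Y=3$ and $\partial W$ is connected. Then either $W$ is stable, or $Y=C\times[0,\infty)$ for a closed surface $C$ and $W$ is a disk bundle over $C$.
\end{proposition}

\begin{proof}
Suppose that $\partial Y$ has a compact component. The double of $Y$ along it has two ends, so it splits, and $Y=C\times[0,\infty)$. Lemma \ref{surface} applies by Lemma \ref{link}(1). Here $\beta$ is a function of the distance from $C$, so the solid tori in that lemma are tubular neighborhoods of fixed circles. They are unknotted, and $W$ is a disk bundle.

Now suppose that $\partial Y$ has no compact component. Give $W$ the action of Theorem \ref{action}. Its orbit space $B$ is a compact $3$--manifold. Every fixed surface reaches $\partial W$, so $\partial B$ is connected. By Lemma \ref{pi1}, $H_1(\partial B;\Q)\to H_1(B;\Q)$ is onto. Writing $\tilde\Q$ and $\tilde\Z$ for coefficients twisted by the orientation of $B$, we get
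\begin{equation}\label{H2}
H^2(B;\tilde\Q)\cong H_1(B,\partial B;\Q)=0 .
\end{equation}

Shrink the cells slightly and thicken the walls. Outside them and the disk bundle, $W$ is a circle bundle over a fixed compact $3$--manifold $Z$. Let $Z^+$ be the union of $Z$ and the quotients of the thickened solid torus walls, which are $2$--handles. Normalize the Seifert invariants $(m,n)$ of these walls by $0\le n<m$. They are bounded, so we may take them to be fixed. The sections used in the normalization extend the circle bundle over $Z^+$, with an Euler class $e_\alpha\in H^2(Z^+;\tilde\Z)$.

This class determines $W$ up to diffeomorphism. It determines the circle bundle and the attaching slopes of the solid tori, while the disk bundle, the remaining walls and the cells are attached uniquely by \cite{Sm} and (T1).

Each cell without fixed points on its boundary gives a boundary sphere of $Z^+$. Over this sphere lies a Seifert fibration of $S^3$ or $S^1\times S^2$ with bounded multiplicities, so the value of $e_\alpha$ on it is bounded. Filling these spheres with balls gives $B$ with a collar of the fixed surfaces removed. By \eqref{H2}, the values on the spheres determine $e_\alpha$ up to torsion. So there are finitely many possibilities for $e_\alpha$.
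\end{proof}

\part{Limits of Dimension Two}

Throughout this part $\ell=2$. By Lemma \ref{pi1}, the regular fiber $F$ is $S^2$ or $T^2$. Let $N$ be the fiber over a point of $\partial X$. If $F=S^2$, then $N$ is a punctured spherical space form of bounded order. If $F=T^2$, then $N$ is a solid torus or $\K$. By the Fibration Lemma, $\partial W(p)$ is an $F$--bundle over $S^1$ when $p\notin\partial X$, and a union $N\cup_FN'$ of two such fibers when $p\in\partial X$.

\section{Conical Balls Over Surfaces}

\begin{proposition}\label{two}
The conical ball $W=W(p)$ is stable. It is either contractible or a smooth disk bundle over a circle or a closed surface.
\end{proposition}

\begin{proof}
We may assume that the second case of Theorem \ref{rescale} occurs. Then $\dim C\le\dim Y-2$, and stability follows from Theorem \ref{noncollapsed} and Proposition \ref{Ythree}.

\emph{Suppose that $\dim Y=4$.} The soul has dimension at most $2$. If it is a point, $W$ is contractible. If it is $S^1$, $T^2$ or $K^2$, apply Lemma \ref{flat} and (T3).

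Otherwise $C$ is $S^2$ or $\RP^2$, and Lemma \ref{surface} applies. Let $\kappa$ be the connected sum of the knots that occur there. We must show that $\kappa$ is trivial. If $C=\RP^2$ and $\kappa$ is nontrivial, then its knot group injects into $\pi_1(\partial W)$, which is virtually cyclic by Theorem \ref{soul}. This is impossible.

If $C=S^2$, then $W$ is the trace of $e$--surgery on $\kappa$ for some integer $e$. By Theorem \ref{soul}, $\partial W$ is topologically $h$--cobordant, as an oriented manifold, to the result of $e$--surgery on the unknot. By geometrization and the classification of lens spaces up to $h$--cobordism (\cite{AB}, \cite[Chapter 14]{Wall}), the two are diffeomorphic as oriented manifolds. Only the unknot has this property \cite{Gab,KMOS}.

\emph{Suppose that $\dim Y=3$.} By Lemma \ref{segment} and Proposition \ref{three}, we need only consider a segment $C=bb'$ such that $d_v\le\frac\pi2$ on $\Sigma_b$, and similarly at $b'$. If $N$ is a ball, then $b,b'\in\partial Y$ and $W\cong D^4$. So let $N$ be a solid torus. It is an invariant neighborhood of an orbit in $\partial W(b)$.

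The exterior of $N$ in $\partial W(b)$ is a solid torus unless $b\notin\partial Y$ and there are exceptional orbits over two directions $e,e'\ne v$. We claim that in this case their orders $m\le m'$ both equal $2$. Suppose that $m'\ge3$. By Lemma \ref{link}(2), all angles at $e'$ are at most $\frac\pi3$. The Core Lemma gives infinitely many $\xi\in\Sigma_b$ with $|v\xi|=\frac\pi2$. Choose one whose distances from $e$ and $e'$ lie in $(0,\pi)$. Hinge comparison gives
\[
0=\cos|v\xi|\ \ge\ \cos|ve'|\cos|e'\xi|+\tfrac12\sin|ve'|\sin|e'\xi| ,
\]
so $|e'\xi|>\frac\pi2$. By Lemma \ref{link}(3), $\partial W(b)=S^1\times S^2$, and hence $m=m'$. The same argument now gives $|e\xi|>\frac\pi2$. Since $|e\xi|+|e'\xi|>\pi$, the comparison angles of the triangle $ee'\xi$ at $e$ and $e'$ have sum greater than $\pi$. Each is at most $\frac\pi3$, a contradiction.

This leaves three possibilities at $b$. If $W(b)=S^1\times D^3$ and the exterior of $N$ is a solid torus, then $W(b)\cong N\times I$ and $W\cong W(b')$. If $W(b)=D^4$, then $N$ is unknotted. If $m=m'=2$, then $W(b)=S^1\times D^3$ and $N$ is a neighborhood of a $(2,1)$--curve. In the last two cases $W(b)$ is a $D^2$--bundle over a disk or a M\"obius band, and $N$ is its restriction to the boundary. The same holds at $b'$. Diffeomorphisms of a solid torus are isotopic to bundle maps, so $W$ is a disk bundle.
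\end{proof}

Let $W_K$ be the mapping torus of $(z,w)\mapsto(\bar z,\bar w)$ on $S^1\times D^2$. It is the disk bundle over $K^2$ with orientable total space and Euler number $0$. Its suspension flow is a circle action, with $\partial W_K/S^1=S^2(2,2,2,2)$.

\begin{corollary}\label{vertex}
Suppose that $F=T^2$.
\begin{enumerate}
\item If $p\notin\partial X$, then $W\cong T^2\times D^2$, and $\pi_1(F)$ injects into $\pi_1(W)$ with finite index.
\item If $\partial W=N\cup_FN'$, then the triple $(W,N,N')$ is stable. If $N$ and $N'$ are both $\K$, then $W\cong W_K$ and their axes $u$ coincide.
\item If $N=\K$, then the circle action on $N$ extends over $N'$, and the resulting action on $\partial W$ extends over $W$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $p\notin\partial X$, or that $N$ and $N'$ are both $\K$. Then $\partial W$ is aspherical, so $W$ is a disk bundle over $T^2$ or $K^2$. The group $\pi_1(F)$ is normal in $\pi_1(\partial W)$, with quotient $\Z$ or $\Z_2*\Z_2$ respectively. By Lemma \ref{pi1} it injects into $\pi_1(W)$. So it meets the normal subgroup generated by the meridian trivially, and commutes with it. Hence the Euler number is $0$. The meridian is central exactly when the quotient is $\Z$. This proves (1) and identifies $W$ with $W_K$ in the other case.

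In $\partial W_K$ the torus $F$ is isotopic to an invariant one. So both axes $u$ are the orbit, and (3) holds in this case. The torus is determined by a primitive class $(m,n)\in H_1(S^1\times\partial D^2)$. The index in Lemma \ref{pi1} is $2|m|$, so $m$ is nonzero and bounded. The diffeomorphism $(z,w)\mapsto(z,zw)$ of $W_K$ changes $n$ by $m$. Hence the triple is stable.

Now let $N'$ be a solid torus with meridian $\mu'$. When it is finite, $\pi_1(\partial W)$ has order
\begin{equation}\label{order}
\Delta(\mu,\mu')\qquad\text{or}\qquad4\,\Delta(u,\mu')\,\Delta(u^*,\mu'),
\end{equation}
according as $N$ is a solid torus with meridian $\mu$ or is $\K$. When it is infinite, $\mu'$ is an axis of $N$. Since $W$ is stable, the intersection numbers in \eqref{order} are bounded. So $(\partial W,N,N')$ is stable, and (T2) gives (2).

It remains to prove (3) for a solid torus $N'$. As $H_1(\partial W;\Z_2)\ne0$, $W$ is not contractible. For $S^1\times D^3$ use (T1). If $W$ is a bundle over $S^2$, the action preserves a Heegaard torus of $\partial W$. By (T4) it is isotopic to a subaction of the standard $T^2$--action, which extends.

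If $W$ is a bundle over $\RP^2$, then a rotation action on $\RP^2$ lifts to $W$, and we compare it with ours on $\partial W$. For a prism manifold the two are isotopic by (T4). For $L(4,1)$ both have two exceptional orbits of order $2$, which determines their slope on the Heegaard torus. For $\RP^3\#\RP^3$ they are conjugate, and every mapping class is represented by an isometry that extends over $W=(S^2\times D^2)/\Z_2$.
\end{proof}

\section{Polygons}

Let $N_1,\dots,N_n$, $n\ge3$, be a cyclic list of solid tori and copies of $\K$, with boundaries identified with $T^2$. The \textbf{polygon} with these \textbf{edges} is obtained from $T^2\times D^2$ by attaching the $N_j\times I$ over consecutive disjoint arcs of $\partial D^2$. Its boundary components $N_j\cup N_{j+1}$ are its \textbf{corners}. A corner is \textbf{Klein} if both its edges are $\K$.

The next proof adapts the reduction that Orlik and Raymond used for torus actions \cite{OR2}.

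\begin{lemma}[Polygon Lemma]\label{polygon}
Consider a sequence of polygons with $n$ edges and at least one corner that is not Klein. Fill all Klein corners, and any of the others, by $4$--manifolds $A_j$ such that the triples $(A_j,N_j,N_{j+1})$ are stable. Assume that the unfilled corners are stable. Then the resulting manifolds are stable.
\end{lemma}

\begin{proof}
Corners that are not Klein have finite mapping class groups, so we may leave all of them unfilled. Call two edges \emph{close} if their axes have bounded intersection numbers. Adjacent edges are close, by hypothesis and \eqref{order}.

First suppose that all edges are close. Then there are finitely many configurations of axes up to $GL_2(\Z)$, so the polygon is stable together with its decomposition. Consider the diffeomorphisms of a Klein corner that preserve its two halves. Up to isotopy, there are finitely many modulo twists along the middle torus. Such a twist extends over the polygon as a twist along $T^2\times\gamma$, where $\gamma\subset D^2$ is an arc that ends at an unfilled corner. So the filled manifold is stable.

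In general we use induction on $n$. For $n=3$ all edges are close. If two nonadjacent solid tori are close, cut the polygon along the hypersurface $N_i\cup(T^2\times I)\cup N_j$ between them. This is $S^1\times S^2$ or a lens space of bounded order. The two pieces are polygons with fewer edges that satisfy the hypotheses. They are stable by induction, and by (T2) they can be glued in only finitely many ways. It remains to find such a pair when not all edges are close.

Suppose that some edge is $\K$. Its axes form a basis, so two edges that are close to it are close to each other. Hence the edges in a maximal chain of copies of $\K$, together with the neighbors of the chain, are all close. Either these are all the edges, or the two neighbors are the required pair.

Suppose that all edges are solid tori, with meridians $\mu_j\in\Z^2$, and that $n\ge4$. Choose $\mu_j$ of greatest Euclidean length. The identity
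\[
\det(\mu_{j-1},\mu_{j+1})\,\mu_j=\det(\mu_{j-1},\mu_j)\,\mu_{j+1}+\det(\mu_j,\mu_{j+1})\,\mu_{j-1}
\]
shows that $N_{j-1}$ and $N_{j+1}$ are close.
\end{proof}

\begin{proof}[Proof of Limit Lemma \ref{limit} when $\dim X=2$]
Choose a nonempty finite set of \emph{vertices} in $X$ that contains all points that are not $(1,\varepsilon)$--strained, and at least three points of each boundary circle. Remove their conical balls from $M_\alpha$. By the Fibration Lemma, what remains is an $F$--bundle over a fixed surface with boundary, with a piece $N\times I$ attached along each arc of $\partial X$.

If $F=S^2$, this remainder is stable. Its boundary components have finite mapping class groups by (T2), and the conical balls are stable. So $M_\alpha$ is stable.

Let $F=T^2$. Then
\[
2\le\chi(M_\alpha)=\sum_{p}\chi(W(p)),
\]
where the sum is over the vertices. By Corollary \ref{vertex}, there is a boundary vertex at which $N$ and $N'$ are not both $\K$. Since $X$ is simply connected, it is a disk.

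For an interior vertex $p$, the projection $\partial W(p)\to S^1$ therefore extends over the complement of $W(p)$. By van Kampen's theorem, $\pi_1(M_\alpha)$ maps onto $\pi_1(W(p))/\pi_1(F)$, so this group is trivial. Hence the $T^2$--bundle extends over $W(p)\cong F\times D^2$. Thus $M_\alpha$ is a polygon with filled corners, and it is stable by Corollary \ref{vertex}(2) and the Polygon Lemma.
\end{proof}

\part{Limits of Dimension One}

Let the $M_\alpha$ be closed and simply connected, and let $\dim X=1$. Then $X$ is an interval, and
\[
M_\alpha=W_0\cup_FW_1,
\]
where the \textbf{ends} $W_0,W_1$ are the conical balls at the endpoints. The regular fiber $F$ is one of the closed manifolds in (T3). By excision, each end $W$ has $H_1(W,F)=0$. Hence
\begin{equation}\label{homology}
H_1(F)\to H_1(W)\ \text{ is onto},\qquad H_3(W;\Z_2)=0 .
\end{equation}

\section{The Ends}

\begin{proposition}\label{ends}
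Each end $W$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $W$ is stable and $F$ is not aspherical.
\item[(b)] $W$ is a disk bundle over a closed surface.
\item[(c)] $W$ is stable and has a local circle action that Seifert fibers $F$ over a topological $2$--sphere.
\item[(d)] $W=A\cup_NA'$, where $A$ and $A'$ are conical balls as in Corollary \ref{vertex}(2), with $\partial A=N\cup E$ and $\partial A'=N\cup E'$. Thus $F=E\cup E'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the second case of Theorem \ref{rescale} occurs.

\emph{Suppose that $\dim Y=4$.} Then $W$ is stable, and by \eqref{homology} the soul has dimension at most $2$. If $F$ is aspherical, Theorem \ref{soul} shows that the soul is $T^2$ or $K^2$. Lemma \ref{flat} then gives (b).

\emph{Suppose that $\dim Y=3$.} By Proposition \ref{Ythree}, we may assume that $W$ is stable, that $\partial Y$ has no compact component, and that $F$ is aspherical.

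If $\pi_1(Y)$ is infinite, then $W$ fibers over $S^1$ by Lemma \ref{flat}. The fiber has virtually nilpotent fundamental group and is bounded by tori. By \eqref{homology} it is not $T^2\times I$ or $\K$. So it is a solid torus, and (b) holds.

Let $\pi_1(Y)$ be finite, and let $B$ be the orbit space of the action of Theorem \ref{action}. Given a loop in $W$, contract the image of one of its powers in $Y$, and lift a fine subdivision of the contraction. This writes the power as a product of conjugates of short loops. By Lemma \ref{pi1}, each short loop is rationally homologous to a multiple of a regular orbit. Hence $b_1(B)=0$ and $\chi(\partial B)=2\chi(B)\ge2$. Since $\partial B$ is connected, it is a sphere. The action has no fixed points on the aspherical manifold $F$, so (c) holds.

\emph{Suppose that $\dim Y=2$.} Then $\dim C\le1$, and we use Lemma \ref{segment}. If $W$ is a conical ball of $Y$, Proposition \ref{two} gives (a) or (b).

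If the regular fiber over $Y$ is $S^2$, then the walls are $S^2\times I$ or punctured space forms of bounded order. The walls and the boundaries of the conical balls have finite mapping class groups, so (a) holds.

Let the regular fiber be $T^2$. The wall $N$ is a solid torus, $\K$ or $T^2\times I$. If $C$ is a circle, then \eqref{homology} forces $N$ to be a solid torus, and (b) holds. If $C$ is a segment and $N\ne T^2\times I$, then (d) holds.

Finally let $C=bb'$ and $N=T^2\times I$. Since $F$ is connected, one endpoint, say $b$, is not in $\partial Y$. Let $m$ be the index in Corollary \ref{vertex}(1). If $m=1$, then $W\cong W(b')$, a case already treated. So let $m>1$. If $b'\in\partial Y$, then $\pi_1(W)$ has a quotient $\Z_m$ that kills $\pi_1(F)$. If $b'\notin\partial Y$, we may assume that its index $m'$ also exceeds $1$. Then $\pi_1(W)$ maps onto $\Z_m*\Z_{m'}$, so $m=m'=2$ by Lemma \ref{pi1}, and the image of $\pi_1(F)$ in $\Z_2\times\Z_2$ is cyclic. Both cases contradict \eqref{homology}.
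\end{proof}

\subsection*{Ends that are not stable}
Suppose that the ends $W$ are pairwise nondiffeomorphic, so that (b) or (d) holds. If they are disk bundles over $T^2$, their boundaries are Nil manifolds with unbounded Euler number.

Otherwise $W=A\cup_NA'$ with $(A,N,E)$ and $(A',N,E')$ fixed. For a disk bundle we get this form by cutting the base into disks and M\"obius bands. Since $\K$ has finite mapping class group, $N$ is a solid torus. Let $D\subset N$ be a meridian disk, and put $\mu=\partial D$ and $T=\partial N\subset F$. We may assume that the gluing maps differ from a fixed one by $n_\alpha$ twists along $D$, where $|n_\alpha|\to\infty$. Thus the axes of $E$ are fixed, while an axis $w$ of $E'$ becomes
\[
w\pm n_\alpha\Delta(w,\mu)\,\mu .
\]
If $\mu$ were the meridian of $E$ or of $E'$, then $F$ would be stable, and so would $W$ by the Polygon Lemma. We are left with three types.

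\begin{enumerate}
\item[(S)] $E$ and $E'$ are solid tori, or exactly one is $\K$ and $\mu=u$. Then $T$ is vertical and $\mu$ is a regular fiber for a Seifert fibration of $F$ over a fixed orbifold $S^2(a,a')$ or $S^2(2,2,a)$. The group $\pi_1(F)$ is finite, of unbounded order, and its center has bounded index.

\item[(P)] Exactly one of $E,E'$ is $\K$, and $\mu\ne u$. Then $F$ is a prism manifold over $S^2(2,2,a_\alpha)$ with $a_\alpha\to\infty$, and $T$ lies over a curve that encloses the two cone points of order $2$. The center of $\pi_1(F)$ has unbounded index.

\item[(N)] Both $E$ and $E'$ are $\K$. Then $T$ is vertical and $\mu$ is a regular fiber for a Seifert fibration of $F$ over $S^2(2,2,2,2)$, $\RP^2(2,2)$ or $K^2$. The Euler number is unbounded, so $F$ is Nil.
\end{enumerate}

To justify (N), consider the two reflections of $H_1(T)$ whose eigenvectors are the axes of $E$ and of $E'$. Their product is the monodromy of a torus bundle that double covers $F$. It is congruent to the identity modulo $2$, and $\pi_1(F)$ is virtually nilpotent, so its trace is $\pm2$. Hence $E$ and $E'$ share an axis. This can happen for infinitely many $n_\alpha$ only if the shared axis is $\mu$.

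In every case $F$ is not stable, and the types are distinguished by $\pi_1(F)$.

\section{Gluing the Ends}

\begin{proof}[Proof of Limit Lemma \ref{limit} when $\dim X=1$]
We distinguish five cases.

\textbf{Case 1: $F$ is Seifert fibered over $T^2$.}
Then $F$ is aspherical and $b_1(F)\ge2$. In (c) and (d) we have $b_1(F)\le1$, so both ends are disk bundles over surfaces. Thus $\pi_1(M_\alpha)$ is the quotient of $\pi_1(F)$ by two cyclic normal subgroups. Since $\pi_1(F)$ has Hirsch length $3$, the quotient is infinite. This case does not occur.

\textbf{Case 2: $F$ is Seifert fibered over $S^2(2,2,2,2)$.}
We claim that each end has a local circle action that induces such a fibration. In (b), $F$ has a second Seifert fibration. So it is flat, and $W=W_K$. In (c), the action induces this fibration, since $F$ has no other fibration over a sphere. In (d), both $E$ and $E'$ are $\K$. Their axes $u$ agree, because $\pi_1(F)$ has infinite center. The circle action on $T$ in the direction $u$ extends over $E$, $E'$ and $N$, and then over $A$ and $A'$, by Corollary \ref{vertex}.

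By (T4), the actions on the two ends agree along $F$ after an isotopy. So $M_\alpha$ has a circle action, and (T5) applies.

\textbf{Case 3: $F$ is stable and not as in Cases 1 and 2.}
By the previous section both ends are stable. The mapping class group of $F$ is finite by (T2) and (T3). So $M_\alpha$ is stable.

\medskip
In the remaining cases the manifolds $F$ are pairwise nondiffeomorphic. So neither end is stable, and both have the same type. We write $W_i=A_i\cup_{N_i}A_i'$, with $D_i$, $\mu_i$ and $T_i$ as above.

\textbf{Case 4: Type (P), or type (N) over $K^2$.}
The Seifert fibration of $F$ is unique up to isotopy by (T4), and so is the curve in its base over which $T_i$ lies. We may therefore assume that $T_0=T_1$. Then $M_\alpha$ is the polygon with edges $N_0,E,N_1,E'$, with its corners filled by $A_0,A_1,A_1',A_0'$. No corner is Klein, and the Polygon Lemma applies.

\textbf{Case 5: Type (S), or type (N) over $\RP^2(2,2)$.}
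Each end gives a Seifert fibration of $F$ over a fixed orbifold $O_i$, with regular fiber $\mu_i$. We claim that the two fibrations are isotopic. If $F$ is not a lens space, this is (T4). If it is, we may assume that one Heegaard torus is vertical for both. Let $w,w'$ be the meridians on this torus. The two fiber slopes have bounded intersection with $w$ and $w'$, while $\Delta(w,w')\to\infty$. So their mutual intersection number is $O(1/\Delta(w,w'))$, and hence $0$.

Let $\nu D_i$ be a tubular neighborhood of $D_i$ in $W_i$ that meets $F$ in a fibered neighborhood $\nu\mu_i$. Put
\[
V_i=W_i\setminus\nu D_i,\qquad Q_i=F\setminus\nu\mu_i\subset\partial V_i .
\]
The twists are supported in $\nu D_i$. So the pair $(V_i,Q_i)$ is fixed, together with the Seifert fibration of $Q_i$ over the complement of a marked disk in $O_i$.

The gluing map of $W_0$ and $W_1$ is isotopic to one that covers an orbifold diffeomorphism $O_0\to O_1$. These orbifolds have finite mapping class groups. So we may assume that the map on the bases is fixed and takes the marked disk to the marked disk. The restrictions $Q_0\to Q_1$ then differ by automorphisms that cover the identity. Up to isotopy and reversal of the fiber, these are classified by $H_1$ of the base of $Q_0$ relative to its boundary. The base is a disk or a M\"obius band, so this group is finite. Hence $V_0\cup_{Q_0=Q_1}V_1$ is stable.

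The rest of $M_\alpha$ is $\nu D_0\cup\nu D_1$, a tubular neighborhood of the $2$--sphere $D_0\cup D_1$. The framing of $\mu_i$ given by $D_i$ is the framing given by the vertical torus $T_i$, and hence is the fiber framing. So $\nu D_0\cup\nu D_1\cong S^2\times D^2$. By (T2) it can be attached in only finitely many ways. Thus $M_\alpha$ is stable.
\end{proof}

This completes the proof of Limit Lemma \ref{limit}, and with it the proof of Theorem \ref{main}.

\section{Appendix: The Fibrations Over the Top Strata}

We prove the Fibration Lemma. Let $S$ be one of the two sets in part (1), or the set of $(\ell-1,\varepsilon)$--strained points of $\partial X$, and let $j=\dim S$.

Interior $(\ell-1,\varepsilon)$--strained points are $(\ell,\tau)$--strained \cite[Corollary 12.8]{BGP}. Applied to the double, the same result shows that near an $(\ell-1,\varepsilon)$--strained boundary point, $X$ is $\tau$--close to a half space on all small scales. Together with \cite[Theorem 9.4]{BGP}, this shows that in all three cases a $j$--strainer map $\phi$ restricts to a $(1+\tau)$--bilipschitz chart of $S$.

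Let $t$ be one of the given strainer functions, or a coordinate of another chart. Its straining direction lies almost in the Euclidean factor determined by $\phi$. Angles between straining directions converge up to an error $\tau$. So there is a linear form $L$ with
\begin{equation}\label{linear}
|dt-L\circ d\phi|<\tau
\end{equation}
on a fixed neighborhood of the given point, both in $X$ and in $M_\alpha$.

\emph{The smooth structure.} Cover $Q$ by centered charts $\phi_a$ of the same small radius $s$, with multiplicity bounded by an absolute constant, and let $\chi_a$ be cutoff functions of $\phi_a$. The map $(\chi_a\phi_a,\,s\chi_a)_a$ embeds a neighborhood $Z$ of $Q$ in $S$ into a Euclidean space. By \eqref{linear}, the image is locally the graph of a $\tau$--Lipschitz map over a $j$--plane. Averaging the normal spaces of these planes gives a transverse field. By Whitehead's theorem \cite{Wh}, $Z$ has a smooth structure in which each $\phi$ is locally a $\tau$--Lipschitz perturbation of a smooth chart.

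\emph{The submersion.} Embed $Z$ smoothly in a Euclidean space, with nearest point projection $\operatorname{pr}$. Let $\psi_a$ be a fine mollification of $(\phi_a|_S)^{-1}$. Using a partition of unity $\lambda_a$ on $M_\alpha$ with bounded gradients, put
\[
\Pi=\operatorname{pr}\Big(\sum\nolimits_a\lambda_a\,\psi_a\circ\phi_a\Big).
\]
On a thin enough neighborhood of $Q$, the maps $\psi_a\circ\phi_a$ are as $C^0$--close to each other as we wish. So the terms involving $d\lambda_a$ are negligible. The differentials of these maps are $\tau$--close by \eqref{linear}. Hence $\Pi$ is a submersion that is $C^1$--close to the charts.

When $j=\ell$, the map $\Pi$ is proper, so it is a bundle. Its fibers are connected, since points of a fiber are joined by short segments. This proves (1). If $\bar t$ is a fine mollification of $t|_S$ on $Z$, then \eqref{linear} shows that $\bar t\circ\Pi$ is $C^1$--close to $t$. This proves (3) in the setting of (1).

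\emph{The boundary.} First construct the submersion $\Pi'$ to the smoothed piece $Z'$ of $\partial X$. The same formula defines a fixed Lipschitz map on a neighborhood of $Z'$ in $X$. Let $h$ be the distance from $\partial X$, choose $\rho$ much smaller than the previous scales, and construct $\Pi$ over the part of $Q$ where $h\ge\rho/4$.

Where $\rho/4\le h\le5\rho$, the pair $(\Pi',h)$ is $\tau$--close to the coordinates of a half space. Mollify it on $Z$ to a smooth map $(\bar\Pi',\bar h)$. By interpolating as above, arrange that $\Pi'=\bar\Pi'\circ\Pi$ where $h\ge\rho/2$. The hypersurface $\{\bar h\circ\Pi=\rho\}$ then separates the $F$--bundle from a region on which, and on whose boundary, $\Pi'$ is a proper submersion. Its fiber $N$ is bounded by one fiber of $\Pi$.

Let $z\in Z'$, and consider the part of this region over the $\rho$--ball about $z$. Since $X$ is close to a half space on all smaller scales, $\nabla d_z$ satisfies the hypothesis of the Star Lemma on it. Hence $N\times D^{\ell-1}\cong W(z)$, which proves (2).

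Finally, approximate a strainer function by a pullback under $\Pi'$ where $h\le3\rho$, and by a pullback under $\Pi$ where $h\ge2\rho$. Take the mollifications fine compared with $\rho$, and use the fixed map $\Pi'|_{Z'}$ as the identification of $Z'$ with the base. By \eqref{linear}, the two approximations differ on the overlap by at most $\tau\rho$, and their differentials by at most $\tau$. Interpolating with a cutoff function of $\bar h/\rho$ proves (3). \qed

\end{document}
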